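\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diag}{diag}

\title{Lines in three-space, sums of products and the Erd\H os--Falconer distance conjecture over prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Erd\H os--Falconer distance conjecture in even dimensions over prime fields, in asymptotic form: a subset of $\F_p^d$ with at least $p^{\frac d2+\epsilon}$ points determines $(1-o(1))p$ distances. For subsets of the unit sphere in odd dimensions we reach the same conclusion with the exponent $\frac{d-1}2$, which answers a question of Hart, Iosevich, Koh and Rudnev over prime fields. Both exponents are sharp. They come from a variance bound for the distance counting function which is optimal up to logarithms. We also show that the exponent $\frac34$ for covering $\F_q^*$ by $A\cdot A+A\cdot A$ cannot be lowered in general finite fields, contrary to a conjecture of the same authors.
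\end{abstract}

\tableofcontents

\section{Introduction}

Throughout, $p$ is an odd prime and $q$ is a power of $p$. For $E\subset\F_q^d$ put
$$\Delta(E)=\{\|x-y\|:x,y\in E\},\qquad \|x\|=x_1^2+\dots+x_d^2 .$$
How many points force $\Delta(E)$ to fill a fixed proportion of the field? Iosevich and Rudnev \cite{IR} showed that $Cq^{\frac{d+1}2}$ points give every distance, and proposed the following.

\begin{conjecture}\label{conj}
If $E\subset\F_q^d$ and $|E|\ge C_\epsilon q^{\frac d2+\epsilon}$, then $|\Delta(E)|\ge cq$.
\end{conjecture}

Hart, Iosevich, Koh and Rudnev \cite{HIKR} disproved this for odd $d$, where $\frac{d+1}2$ is the true exponent. The even case remained. In the plane, the exponent $\frac43$ was obtained for all $q$ in \cite{CEHIK,BHIPR}, and $\frac54$ for prime fields in \cite{MPPRS}. In every even dimension, the exponent $\frac d2+\frac13$ is now known for all $q$ (\cite{Zh,PSX}), and $\frac d2+\frac14$ for prime fields (\cite{PSX}). Following the Szemer\'edi--Trotter theorem of Lewko \cite{Le} and of Miao and Xie \cite{MX}, Pham, Shen, Tran and Xue came within a logarithm of the conjecture for prime fields.

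\begin{theorem}[\cite{PSTX}]\label{pstx}
Let $d$ be even, $E\subset\F_p^d$, $|E|>p^{\frac d2}$ and $\mathcal L=\log(2+p^{\frac d2+1}/|E|)$. Then
$$|\Delta(E)|\ge c\min\left\{\frac p{\mathcal L},\ \frac{|E|}{p^{\frac d2-1}\mathcal L^2}\right\}.$$
\end{theorem}

When $|E|=p^{\frac d2+\epsilon}$ with $\epsilon$ small, this yields a proportion $c/\log p$ of the distances. Our main result, Theorem \ref{even}, yields a proportion $1-o(1)$. In particular, Conjecture \ref{conj} is true for even $d$ and prime $q$.

The paper \cite{HIKR} also treats subsets of the unit sphere $S\subset\F_q^d$. There $Cq^{\frac d2}$ points are shown to give a positive proportion of the distances, and the authors ask whether $q^{\frac{d-1}2+\epsilon}$ points might suffice when $d$ is odd. Theorem \ref{sphere} shows that they do in prime fields.

A third result of \cite{HIKR} is that $A\cdot A+A\cdot A\supseteq\F_q^*$ whenever $|A|>q^{\frac34}$, and it is conjectured there that $\frac34$ can be replaced by $\frac12+\epsilon$. Theorem \ref{arith} shows that, as a statement about all finite fields, their result is already sharp up to a factor of $2+o(1)$.

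We do not settle Conjecture \ref{conj} for even $d$ over non-prime fields. The asymptotic form proved here is false in that generality (Remark \ref{nonprime}).

The proof converts distances into intersections of lines in $\PP^3$, following Elekes and Sharir \cite{ES} and Guth and Katz \cite{GK}; see \cite{RS} for the sphere. Points of $\PP^3$ which lie on about the expected number of lines are handled by an inequality with sharp leading constant, Theorem \ref{bulk}. This uses the method of multiplicities of \cite{DKSS}, and is related to the Kakeya maximal estimate of \cite{EOT}. Richer points are handled by Theorem \ref{tail}. Its first step, interpolation with slope variables, is due to \cite{Le,MX} in the plane (see the exposition \cite{Yu}) and to \cite{PSTX} in space. The rich point estimate of \cite{PSTX} requires fewer than $p^2/6$ lines, whereas we must deal with many more, and we continue by a different argument based on Hilbert functions. Two further devices are borrowed: the use of a reflected set with isotropic fibres of comparable size, from \cite{PSTX}, and the descent to two dimensions, from \cite{PSX}.

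\section{Statement of results}

We write $X\lesssim Y$ for $X\le CY$. Constants are absolute, except that they may depend on $d$ in statements about $\F_p^d$. Varieties are taken over $k=\overline{\F}_p$.

\subsection{Key incidence estimates}

Let $Q$ be a non-degenerate quadratic form over $\F_p$ in two or three variables. In the first case put $\Sigma=\F_p^2$ and $\mathcal T=\F_p^*$. In the second, fix $c\ne0$ and put $\Sigma=\{x\in\F_p^3:Q(x)=c\}$ and $\mathcal T=\F_p\setminus\{0,4c\}$.

\begin{theorem}\label{L2}
Let $E\subset\Sigma$ with $|E|\ge p\log p$, and let
$$\nu(t)=|\{(a,b)\in E\times E:Q(a-b)=t\}|.$$
Then
\begin{equation}\label{var}
\sum_{t\in\mathcal T}\left(\nu(t)-\frac{|E|^2}p\right)^2\lesssim|E|^3(\log p)^6 .
\end{equation}
\end{theorem}

\begin{remark}
Only the logarithm can be improved. Take $Q=\|\cdot\|$ and $E=I\times\F_p$, where $I$ is an interval with $|I|\le p/8$. With $\chi$ the quadratic character,
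$$\nu(t)-|E|^2/p=p\sum_{x,x'\in I}\chi(t-(x-x')^2).$$
Since $\sum_t\chi(t-\alpha)\chi(t-\beta)$ is $p-1$ for $\alpha=\beta$ and $-1$ otherwise, the left side of (\ref{var}) is $\gtrsim p^3|I|^3=|E|^3$.
\end{remark}

Theorem \ref{L2} rests on two results about lines. The first is valid in every finite field. We write $\mult_gF$ and $\mult_\ell F$ for the order of vanishing of a form $F$ at a point $g$ and along a line $\ell$.

\begin{theorem}\label{bulk}
Let $L$ be a family of $n\ge1$ lines in $\PP^3$ defined over $\F_q$, repetitions allowed. Suppose that
$$\sum_{\ell\in L}\mult_\ell F\le M\deg F$$
for every non-zero form $F$ over $k$. Let $r(g)$ be the number of lines of $L$ through $g$, and let $\mu=n/(q^2+1)$. Then, summing over $g\in\PP^3(\F_q)$,
\begin{equation}\label{threehalves}
\sum_g r(g)^{\frac32}\le(n+qM)^{\frac32},
\end{equation}
\begin{equation}\label{gap}
\sum_g\frac{(r(g)-\mu)^2}{\sqrt{\max\{r(g),\mu\}}}\le4qM\sqrt{n+qM}.
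\end{equation}
\end{theorem}

Let $\Gr$ be the Grassmannian of lines in $\PP^3$, with degrees taken in the Pl\"ucker embedding. The \emph{order} $\ord Z$ of a surface $Z\subset\Gr$ is the number of its lines through a general point, counted with multiplicity.

\begin{theorem}\label{tail}
Let $X\subset\PP^3(k)$ consist of $m\ge1$ points, let $\kappa\ge1$ be an integer, and put $s=\lceil40\sqrt{m/\kappa^3}\,\rceil$. Suppose that $42^5\kappa s<p$. Then any finite set of lines, each containing at least $\kappa$ points of $X$, lies in $Z_0\cup Z_1\cup Z_2\cup Z_3$, where $Z_j\subset\Gr$ is closed, is empty or of pure dimension $j$, and
$$|Z_0|\lesssim\kappa^2s^4,\quad\deg Z_1\lesssim\kappa s^3,\quad\deg Z_2\lesssim\kappa s^2,\quad\ord Z_2\lesssim s^2,\quad\deg Z_3\lesssim s .$$
\end{theorem}

\subsection{Arithmetic result}

\begin{theorem}\label{arith}
Let $q=r^4$, where $r$ is a power of an odd prime. There is a set $A\subset\F_q$ with
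$$|A|=\tfrac12(r-1)(r^2-1)=\left(\tfrac12-o(1)\right)q^{\frac34}\qquad\text{and}\qquad1\notin A\cdot A+A\cdot A .$$
\end{theorem}

\subsection{Distance set results}

\begin{theorem}\label{even}
Let $d\ge2$ be even and let $E\subset\F_p^d$ be non-empty. Then
$$|\F_p\setminus\Delta(E)|\lesssim(\log p)^6\left(1+\frac{p^{\frac d2+1}}{|E|}\right).$$
In particular, $|\Delta(E)|=(1-o(1))p$ if $|E|/(p^{\frac d2}(\log p)^6)\to\infty$.
\end{theorem}

\begin{theorem}\label{sphere}
Let $d\ge3$ be odd and let $E$ be a non-empty subset of $S=\{x\in\F_p^d:\|x\|=1\}$. Then
$$|\F_p\setminus\Delta(E)|\lesssim(\log p)^6\left(1+\frac{p^{\frac{d+1}2}}{|E|}\right).$$
In particular, $|\Delta(E)|=(1-o(1))p$ if $|E|/(p^{\frac{d-1}2}(\log p)^6)\to\infty$.
\end{theorem}

Both theorems are proved for arbitrary non-degenerate forms. The exponents $\frac d2$ and $\frac{d-1}2$ are sharp, even if one asks only for a positive proportion of the distances; see Section \ref{optimal}. We make no claim about the best power of the logarithm.

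\begin{remark}\label{nonprime}
Theorem \ref{even} fails over general fields, by an example of Murphy and Petridis \cite{MP}. Let $q=r^3$ with $r\equiv1\pmod4$, so that $\|\cdot\|$ is equivalent to $x_1x_2$ on $\F_q^2$. Take $\theta\notin\F_r$ and $E=V\times V$, where $V=\F_r+\F_r\theta$. Then $|E|=q^{\frac43}$. The distances are the values at $\theta$ of the polynomials of degree at most two which split over $\F_r$, and there are only $(\frac12+o(1))q$ of these.
\end{remark}

\section{Proof of the geometric results: Theorems \ref{bulk} and \ref{tail}}

\subsection{Proof of Theorem \ref{bulk}}

Let $F$ be a non-zero form, $\ell\in L$ and $j=\mult_\ell F$. Choose coordinates with $\ell=\{x_2=x_3=0\}$, and expand $F$ in $x_2,x_3$. Some monomial of degree $j$ has as coefficient a non-zero binary form of degree $\deg F-j$. This form vanishes to order at least $\mult_gF-j$ at each of the $q+1$ rational points $g$ of $\ell$. Hence
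$$\sum_{g\in\ell(\F_q)}\mult_gF\le\deg F+q\mult_\ell F .$$
Summing over $L$ gives
\begin{equation}\label{multsum}
\sum_gr(g)\mult_gF\le(n+qM)\deg F .
\end{equation}

Put $U=\sum_gr(g)^{3/2}$ and let $\lambda\to\infty$. Vanishing to order at least $\lambda\sqrt{r(g)}$ at every $g$ imposes $(1+o(1))\lambda^3U/6$ linear conditions. These can be met by a non-zero form of degree $(1+o(1))\lambda U^{1/3}$. Thus (\ref{multsum}) gives $U\le(n+qM)U^{1/3}$, which is (\ref{threehalves}).

There are $(q+1)(q^2+1)$ rational points, so $\mu$ is the mean of $r$. By Taylor's theorem,
$$r^{\frac32}-\mu^{\frac32}-\tfrac32\mu^{\frac12}(r-\mu)\ge\frac{3(r-\mu)^2}{8\sqrt{\max\{r,\mu\}}}.$$
The sum of the left side over all $g$ is
$$U-\frac{q+1}{\sqrt{q^2+1}}\,n^{\frac32}\le(n+qM)^{\frac32}-n^{\frac32}\le\tfrac32qM\sqrt{n+qM}.$$
This proves (\ref{gap}).

\subsection{A lower bound for Hilbert functions}

Fix $\kappa$. Let $R=k[x,y,z,u,v]$, and let $V_j$ be the span of the monomials $x^{i_1}y^{i_2}z^{i_3}u^{i_4}v^{i_5}$ with
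$$i_1+i_2+i_3+\kappa(i_4+i_5)\le\kappa j .$$
The monomials of $V_1$ embed $\A^5$ in a projective space. Since $V_j$ is spanned by $j$-fold products from $V_1$, it consists of the restrictions of the forms of degree $j$. The degree of a subvariety of $\A^5$ will always mean the degree of its closure in this embedding. Comparison with a volume gives $\dim V_j\ge\kappa^3j^5/120$, with asymptotic equality as $j\to\infty$. So $\deg\A^5=\kappa^3$.

For an ideal $\fq$ put $H_\fq(j)=\dim V_j/(V_j\cap\fq)$. If $Y$ is irreducible of dimension $e$, with ideal $I(Y)$, then Chardin's inequality \cite{Ch} states that
\begin{equation}\label{chardin}
H_{I(Y)}(j)\le\deg Y\binom{j+e}e .
\end{equation}
We need a converse in the style of Chardin and Philippon \cite{CP}. The proof uses the duality of Scheja and Storch \cite{SS}.

\begin{lemma}\label{hilbert}
Let $Y$ be an $e$-dimensional irreducible component of the zero set of $\mathcal S\subset V_\delta$, where $\delta\ge1$, and let $\fp=I(Y)$. Let $\fq\supset\mathcal S$ be a $\fp$-primary ideal, and let $\lambda$ be the length of $R_\fp/\fq R_\fp$. Then for $j\ge5\delta$,
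$$H_\fq(j)\ge\lambda\deg Y\binom{j-5\delta+e}e .$$
\end{lemma}

\begin{proof}
Choose general linear combinations $f_1,\dots,f_{5-e}$ of elements of $\mathcal S$, so that $Y$ is still a component of their zero set. Choose general $\xi_1,\dots,\xi_e\in V_1$, so that $k(Y)$ has degree $\deg Y$ over $k(\xi_1,\dots,\xi_e)$. Let $K=k(T_1,\dots,T_e)$ and $f_{5-e+i}=\xi_i-T_i$.

Then $f_1,\dots,f_5$ are polynomials over $K$ in five variables, which we rename $\mathbf x=(x_1,\dots,x_5)$. The variety $Y$ defines an isolated closed point of their zero set, with local algebra $B=R_\fp/(f_1,\dots,f_{5-e})$.

We claim that $V_{5\delta}$ spans $B$ over $K$. Write
$$f_i(\mathbf x)-f_i(\mathbf x')=\sum_la_{il}(\mathbf x,\mathbf x')(x_l-x_l'),\qquad a_{il}\in V_\delta\otimes K[\mathbf x'],$$
and put $J=\det(a_{il})\in V_{5\delta}\otimes K[\mathbf x']$. By Cramer's rule, $(x_l-x_l')J=0$ in $B\otimes_KB$. Therefore
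$$\Phi:\operatorname{Hom}_K(B,K)\to B,\qquad\Phi(\phi)=(1\otimes\phi)J,$$
is $B$-linear, and its image lies in the span of $V_{5\delta}$. By counting dimensions, it suffices to show that $\Phi$ is injective.

Extend scalars to $\overline K$. A non-zero kernel contains a simple submodule, and hence contains evaluation at some isolated zero $\zeta$ of $f_1,\dots,f_5$. The image of this evaluation is $\det(a_{il}(\mathbf x,\zeta))$, where $f_i=\sum_la_{il}(\mathbf x,\zeta)(x_l-\zeta_l)$. By Wiebe's lemma (\cite[\S2.3]{BH}), such a determinant generates the socle of the local algebra of a complete intersection at $\zeta$. So it is not zero, and the claim follows.

The quotient $R_\fp/\fq R_\fp$ of $B$ has dimension $\lambda\deg Y$ over $K$, and we may choose a basis for it in $V_{5\delta}$. The products of these basis elements with the monomials of degree at most $j-5\delta$ in $\xi_1,\dots,\xi_e$ lie in $V_j$ and are linearly independent over $k$ modulo $\fq$.
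\end{proof}

\subsection{Varieties swept out by lines}

The \emph{lift} of the line $y=ux+y_0$, $z=vx+z_0$ is the curve
$$\{(x,\,ux+y_0,\,vx+z_0,\,u,\,v):x\in k\}\subset\A^5 .$$
Every point of $\A^5$ lies on exactly one lift. The derivation $\partial=\partial_x+u\partial_y+v\partial_z$ differentiates along lifts and maps $V_j$ into $V_{j+1}$. On a lift, an element of $V_j$ is a polynomial in $x$ of degree at most $\kappa j$. For irreducible $Y$ put
$$\omega(Y)=s^{\dim Y}\deg Y .$$

\begin{lemma}\label{dichotomy}
Suppose that $42^5\kappa s<p$. Let $Y\subset\A^5$ be irreducible, with $I(Y)\cap V_s\ne0$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There is $P\in I(Y)\cap V_{42^5s}$ with $\partial P\notin I(Y)$.
\item[(b)] $Y$ is contained in an irreducible variety $Y'\ne\A^5$ which is a union of lifts and satisfies $\omega(Y')\lesssim\omega(Y)$.
\end{enumerate}
\end{lemma}

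\begin{proof}
Assume that (a) fails. For $0\le i\le5$ put $\delta_i=42^is$. Let $W_i$ be the zero set of $I(Y)\cap V_{\delta_i}$, and let $e_i$ be the largest dimension of a component of $W_i$ containing $Y$. Since $4\ge e_0\ge\dots\ge e_5\ge0$, we have $e_i=e_{i+1}=e$ for some $i\le4$. An $e$-dimensional component $Y'\supset Y$ of $W_{i+1}$ is then also a component of $W_i$. Put
$$\fp=I(Y'),\qquad\fq=\{P\in\fp:\partial P\in\fp\},\qquad j=41\delta_i .$$
By the Leibniz rule, $\fq$ is a $\fp$-primary ideal. Let $\lambda$ be its length.

If $P\in I(Y)\cap V_j$, then $P$ and $\partial P$ both lie in $I(Y)\cap V_{\delta_{i+1}}\subset\fp$, because (a) fails. So $I(Y)\cap V_j\subset\fq\subset\fp\subset I(Y)$, and the three ideals have the same intersection with $V_j$. Lemma \ref{hilbert}, with $\mathcal S=I(Y)\cap V_{\delta_i}$, gives
$$\lambda\deg Y'\binom{36\delta_i+e}e\le H_\fp(j)=H_{I(Y)}(j).$$
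Applying (\ref{chardin}) to $Y$, we get $\omega(Y')\lesssim\omega(Y)$. Applying it to $Y'$, we get $\lambda\le(41/36)^4<2$. Thus $\fq=\fp$, that is, $\partial\fp\subset\fp$.

Take $P\in\mathcal S$ and a lift through a point of $Y'$. On this lift $P$ has degree less than $p$, and all its derivatives vanish at that point. So it vanishes on the lift. The union of the lifts meeting $Y'$ is therefore an irreducible subset of $W_i$ containing the component $Y'$, and must equal $Y'$.
\end{proof}

\subsection{Proof of Theorem \ref{tail}}

Choose general affine coordinates $x,y,z$, so that $X\subset\A^3$ and all the given lines have lifts. We look for a non-zero $F\in V_s$ with
$$F(x_0+\tau,\,y_0+u\tau,\,z_0+v\tau,\,u,\,v)\equiv0\pmod{\tau^{s+1}}\qquad\text{for all }(x_0,y_0,z_0)\in X .$$
For $j\le s$, the coefficient of $\tau^j$ has degree at most $2s$ in $u,v$. So each point imposes at most $(s+1)\binom{2s+2}2\le12s^3$ conditions. Since $\kappa^3s^5/120>12ms^3$, such an $F$ exists. On the lift of each given line it has at least $\kappa(s+1)$ zeros, counted with multiplicity, and so it vanishes there.

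Start with the components $Y$ of $\{F=0\}$, for which $\sum\omega(Y)\le\kappa^3s^5$. If (b) of Lemma \ref{dichotomy} holds for $Y$, replace $Y$ by $Y'$ and set it aside. Otherwise take $P$ as in (a), and replace $Y$ by the components of $Y\cap\{\partial P=0\}$. These have smaller dimension and contain every lift lying in $Y$. By B\'ezout's theorem their total weight is $\lesssim\omega(Y)$. Repeat, discarding isolated points. After a bounded number of rounds, the given lifts are covered by irreducible varieties $Y\ne\A^5$ which are unions of lifts, with
\begin{equation}\label{budget}
\sum\omega(Y)\lesssim\kappa^3s^5 .
\end{equation}

Each such $Y$ is the product of $\A^1$ with a dense open subset of an irreducible variety $Z\subset\Gr$. We bound $\deg Y$ from below by cutting $Y$ with $\dim Y$ elements of $V_1$ and counting isolated intersection points with multiplicity (\cite[Chapter 12]{Fu}). Two kinds of equation are available in $V_1$. One defines a union of $\kappa$ parallel planes in $\A^3$. The other says that the direction $(1,u,v)$ is parallel to a given plane. All planes below are general, so the Schubert conditions which occur meet $Z$ properly and inside the open subset.
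\begin{itemize}
\item If $Z$ is a point, then $\deg Y=\kappa$.
\item If $Z$ is a curve, two unions of planes meet in $\kappa^2$ lines, each of which meets $\deg Z$ members of $Z$. So $\deg Y\ge\kappa^2\deg Z$.
\item If $Z$ is a surface, three unions of planes give $\deg Y\ge\kappa^3\ord Z$. A general plane contains $\deg Z-\ord Z$ members of $Z$. Cutting with two unions of planes, and requiring the direction to be parallel to the first, gives $\deg Y\ge\kappa^2(\deg Z-\ord Z)$.
\item If $Z$ is a threefold, a general plane pencil contains $\frac12\deg Z$ of its members. Three unions of planes and one condition on the direction give $\deg Y\ge\frac12\kappa^3\deg Z$.
\end{itemize}
Substituting these bounds in (\ref{budget}) proves the theorem.

\section{Proof of the $L^2$ estimate: Theorem \ref{L2}}

\subsection{Motions and lines}

We shall use a group of motions $G\subset\PP^3(\F_p)$, and lines $\ell_{ab}\subset\PP^3$ indexed by pairs of points of $\Sigma$, with the following properties. Properties (G2)--(G4) refer to the corresponding varieties over $k$.
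\begin{enumerate}
\item[(G1)] $|G|=p^3+O(p^2)$. For $a,b\in\Sigma$ the line $\ell_{ab}$ is defined over $\F_p$, and $\ell_{ab}\cap G$ consists of the $p\pm1$ motions taking $a$ to $b$. Two pairs of points at the same distance $t\in\mathcal T$ are related by a motion.
\item[(G2)] $\Sigma$ is an open subset of $\PP^1\times\PP^1$, with coordinates $a=(a_1,a_2)$, and motions act on each factor separately. The stabilizer of a point acts faithfully on the tangent plane by matrices $\diag(\theta,\theta^{-1})$. The reflection $a^*=(a_2,a_1)$ preserves rational points and distances.
\item[(G3)] The map $(a,b)\mapsto\ell_{ab}\in\Gr$ is given by polynomials of bounded degree and is at most two-to-one.
\item[(G4)] There is a plane or smooth quadric $\mathcal Q$, with two coordinates in which a form of degree $\delta$ has degree at most $\delta$ in each, such that $\ell_{ab}$ crosses $\mathcal Q$ transversally at the point $(a_2,b_1)$. In suitable affine coordinates centred there, its direction is $(1,\alpha(a_1),\beta(b_2))$, where $\alpha,\beta$ are injective and depend only on that point. The same holds with the indices $1,2$ exchanged.
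\end{enumerate}

\emph{The plane.} Identify $Q$ with the norm $a\bar a$ on $\F_{p^2}$ or on $\F_p\times\F_p$. The motions are the maps $a\mapsto(\xi a+\eta)/\bar\xi$ with $\xi$ invertible. Here $(\xi,\eta)$ is taken up to a factor in $\F_p^*$, and so is a point of $\PP^3(\F_p)$. Every element of norm one has the form $\xi/\bar\xi$, which gives (G1) with $\ell_{ab}=\{\xi a+\eta=\bar\xi b\}$. Over $k$ the algebra becomes $k\times k$, and conjugation exchanges the coordinates. This gives (G2). In the chart $\xi_2=1$ the line is
$$\eta_1=b_1-\xi_1a_1,\qquad\eta_2=\xi_1b_2-a_2 ,$$
which gives (G3) and (G4) with $\mathcal Q=\{\xi_1=0\}$. For the exchanged version use $\{\xi_2=0\}$.

\emph{The sphere.} After scaling, $Q=-\det$ on the $2\times2$ matrices of trace zero. Let $G=PGL_2(\F_p)\cong SO_3(\F_p)$ act by conjugation, and let $\ell_{ab}=\{g:ga=bg\}$. Two points at a distance in $\mathcal T$ span a non-degenerate plane, so the last part of (G1) follows from Witt's theorem. Let $a_1,a_2\in\PP^1$ be the eigenlines of $a$ for $\sqrt c$ and $-\sqrt c$. Then $a^*=-a$, and (G2) holds.

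Let $\mathcal Q=\{\det=0\}$, with the kernel and the image as coordinates. The line $\ell_{ab}$ meets $\mathcal Q$ exactly at $(a_2,b_1)$ and $(a_1,b_2)$, which gives (G3). Choose bases in which the first point is $\diag(1,0)$. The second is then
$\left(\begin{smallmatrix}\alpha\beta&\beta\\ \alpha&1\end{smallmatrix}\right)$,
where $\alpha$ and $\beta$ are affine coordinates of $a_1\ne a_2$ and $b_2\ne b_1$. This gives (G4).

\subsection{Regular sets}

For an irreducible curve $\Gamma\subset\PP^1\times\PP^1$, let $d_i(\Gamma)$ be the degree of the $i$th coordinate on $\Gamma$, and put $\deg\Gamma=d_1+d_2$. We call $\Gamma$ a \emph{null line} if one coordinate is constant on it.

\begin{definition}
A set $E\subset\Sigma$ is \emph{$N$-regular} if there are numbers $h\ge1$ and $1\le D\le w$, with $Dw\le N$, such that
\begin{enumerate}
\item[(R1)] the coordinate $a_2$ takes at most $N/h$ values on $E$, each at most $h$ times;
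\item[(R2)] $|E\cap\Gamma|\le w\deg\Gamma$ for every curve $\Gamma$;
\item[(R3)] $E$ lies on a reduced curve $\Omega$ of degree at most $D$, whose components either all satisfy $d_2\ge d_1$ or all satisfy $d_1\ge d_2$.
\end{enumerate}
\end{definition}

Note that (R1) implies $|E|\le N$.

\begin{lemma}\label{decomp}
Every $E\subset\Sigma$ can be partitioned into $O(\log p)$ sets $E_i$, and each $E_i$ into $O(\log p)$ sets which are $16|E_i|$-regular.
\end{lemma}

\begin{proof}
Let $E_i$ consist of the points whose second coordinate is taken more than $2^{i-1}$ and at most $2^i$ times on $E$. All subsets of $E_i$ satisfy (R1) with $h=2^i$ and $N=2|E_i|$.

Let $w$ descend through the powers of two, from the first one exceeding $|E_i|$ down to $1$. At stage $w$, as long as some irreducible $\Gamma$ contains more than $\frac w2\deg\Gamma$ remaining points of $E_i$, remove those points. Nothing is left after stage $1$.

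The set $B$ removed at stage $w$ satisfies (R2), because the previous stage had ended. It lies on the chosen curves, whose total degree $D$ is at most $2|B|/w$. By parameter counting, $B$ also lies on a curve of degree at most $2\sqrt{|B|}$. Hence $|B|\le4w^2$ and $D\le8w$. Replace $w$ by $8w$, and split $B$ in two according to whether the curve which removed a point has $d_2\ge d_1$.
\end{proof}

In the next three lemmas $E$ is non-empty and $N$-regular, and
$$L=(\ell_{ab})_{(a,b)\in E\times E^*}.$$
Lines of $L$ are counted with their repetitions, so $|L|\le N^2$. For $g\in G$, the number of them through $g$ is
$$r(g)=r_E(g)=|\{a\in E:ga\in E^*\}|\le N .$$

The first lemma uses the fact that $L$ crosses $\mathcal Q$ in a grid.

\begin{lemma}\label{grid}
Every non-zero form $F$ satisfies $\sum_{\ell\in L}\mult_\ell F\le4N\deg F$.
\end{lemma}

\begin{proof}
We use the Schwartz--Zippel lemma with multiplicities (\cite{DKSS}): the multiplicities of a non-zero polynomial $f$ in two variables on a grid $T\times T$ sum to at most $|T|\deg f$.

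No line of $L$ lies in $\mathcal Q$, so after dividing by a power of the equation of $\mathcal Q$ we may assume that $F|_{\mathcal Q}\ne0$. Let $T$ be the set of second coordinates of points of $E$, which is also the set of first coordinates of points of $E^*$. By (G4), each line of $L$ passes through a point $(a_2,b_1)\in T\times T$ of $\mathcal Q$, and
$$\sum_{g\in T\times T}\mult_gF\le\sum_{g\in T\times T}\mult_g(F|_{\mathcal Q})\le2|T|\deg F .$$

Fix $g\in T\times T$, and let $F_g$ be the lowest homogeneous part of $F$ at $g$. It has degree $\mult_gF$, and it vanishes to order at least $\mult_\ell F$ at the direction of any line $\ell$ through $g$. By (G4) and (R1), the pairs with $(a_2,b_1)=g$ have distinct directions, which lie in a grid of side at most $2h$. Their contribution is therefore at most $2h\mult_gF$. Since $h|T|\le N$, the lemma follows.
\end{proof}

\begin{lemma}\label{count}
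Suppose that $N<p^2$, and let $Z\subset\Gr$ be irreducible. The number of lines of $L$ in $Z$ is at most a constant times
$$1,\qquad w\deg Z,\qquad N\deg Z+w^2\ord Z,\qquad wN\deg Z,$$
according as $\dim Z=0,1,2,3$.
\end{lemma}

\begin{proof}
By (G3) and B\'ezout's theorem, the components $Z'$ of the closure in $(\PP^1)^4$ of the preimage of $Z$ have dimension at most $\dim Z$ and total degree $O(\deg Z)$. We count the points of $E\times E^*$ on them. The case of a point is clear.

\emph{Curves.} If $Z'\not\subset\Omega\times\Omega^*$, B\'ezout's theorem gives $O(D\deg Z')$ points. Otherwise one of the two projections, say the first, maps $Z'$ onto a component $\Gamma$ of $\Omega$ with some degree $e$, where $e\deg\Gamma\le\deg Z'$. The fibre over $a$ has at most $e\mult_a\Gamma$ points. By the genus formula and (R2),
$$\sum_{a\in E}\mult_a\Gamma\le|E\cap\Gamma|+(\deg\Gamma)^2\le2w\deg\Gamma .$$
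In both cases there are $O(w\deg Z')$ points.

\emph{Surfaces.} If $Z'\not\subset\Omega\times\Omega^*$, the points lie on a curve of degree $O(D\deg Z')$, so there are $O(N\deg Z')$ of them. Otherwise $Z'=\Gamma\times\Gamma'$, a product of components of $\Omega$ and $\Omega^*$, and there are at most $w^2\deg\Gamma\deg\Gamma'$ points. At most two components of the preimage are of this kind.

Suppose that $d_2\ge d_1$ on the components of $\Omega$, the other case being symmetric. Then $d_1\ge d_2$ on $\Gamma'$. Since $D\le\sqrt N<p$, the map $(a,b)\mapsto(a_2,b_1)$ is separable on $Z'$. By (G4), a general point of $\mathcal Q$ thus lies on at least $d_2(\Gamma)d_1(\Gamma')$ distinct lines of $Z$. It lies on only finitely many, because the pairs $(g,\ell)$ with $\ell\in Z$ and $g\in\ell\cap\mathcal Q$ form a proper closed subset of an irreducible threefold. Hence
$$\ord Z\ge d_2(\Gamma)d_1(\Gamma')\ge\tfrac14\deg\Gamma\deg\Gamma' .$$

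\emph{Threefolds.} The pairs are zeros of a non-zero polynomial $f(a,b)$ of degree $O(\deg Z)$. By (R2), there are $O(w\deg Z)$ points $a\in E$ with $f(a,\cdot)\equiv0$. For each other $a$, there are $O(w\deg Z)$ zeros $b\in E^*$.
\end{proof}

\subsection{Rich motions}

\begin{lemma}\label{rich}
There is an absolute constant $C_0>1$ such that if $N\ge p$ and $\rho\ge C_0N^2/p^2$, then
$$|\{g\in G:r(g)\ge\rho\}|\lesssim N^3/\rho^2 .$$
\end{lemma}

\begin{proof}
Let $X$ be this set and $m=|X|$. We may assume that $m\ge1$. Then $\rho\le N$, so $N<p^2$ and $D<p$.

\emph{The case of large $\rho$.} Let $\Omega_0$ be the union of the components of $\Omega$ which are not null lines. Call a point of $\Omega_0$ \emph{good} if it is a smooth point whose tangent is not a null direction. Since $D<p$, neither partial derivative of the equation of $\Omega_0$ vanishes on a component. So all but $O(D^2)$ points of $\Omega_0$ are good. The same applies to $\Omega_0^*$.

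Fix $g\in G$. All but $O(D^2)$ of the points counted by $r(g)$ lie on a common component of $\Omega$ and $g^{-1}\Omega^*$. Such a component is not a null line: by (R3), the null lines of $\Omega$ and of $\Omega^*$ belong to different rulings, and $g$ preserves each ruling. So, with $O(D^2)$ exceptions, $a$ and $b=ga$ are good, and $g$ carries the tangent of $\Omega_0$ at $a$ to that of $\Omega_0^*$ at $b$. By (G2), at most two motions do this for a given pair $(a,b)$. Hence, for an absolute constant $C_1$,
$$\sum_{g\in G}\max\{r(g)-C_1D^2,0\}\le2N^2 .$$
If $\rho\ge2C_1D^2$, this gives $m\rho^2\le4N^2\rho\le4N^3$.

\emph{The case $\rho<2C_1D^2$.} Put
$$\Lambda=\frac{m\rho^2}{N^3},\qquad\kappa_0=\frac{m\rho}{2N^2}.$$
We must show that $\Lambda\lesssim1$, and may assume that $\Lambda\ge4$, so that $\kappa_0\ge2$. There are at least $m\rho$ incidences between $X$ and $L$. The lines with fewer than $\kappa_0$ points of $X$ account for at most $m\rho/2$ of them. So, if $n_\kappa$ is the number of lines of $L$ with at least $\kappa$ points of $X$,
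\begin{equation}\label{dyadic}
m\rho\lesssim\sum_\kappa\kappa\,n_\kappa ,
\end{equation}
where $\kappa$ runs over the powers of two with $\kappa_0/2\le\kappa\le\min\{m,p+1\}$.

Suppose first that $\kappa<16m^{1/3}$. The number $s$ of Theorem \ref{tail} is then $\lesssim\sqrt{m/\kappa^3}$. Thus $\kappa s\lesssim\sqrt{m/\kappa_0}\lesssim N/\sqrt\rho$, and that theorem applies if $C_0$ is large enough. Together with Lemma \ref{count} it gives
$$n_\kappa\lesssim(\kappa s^2)^2+(\kappa s^2)(sw)+(\kappa s^2)N+(sw)^2+(sw)N .$$
Put $\epsilon=\Lambda^{-1}(\kappa_0/\kappa)^{3/2}\le1$. From
$$\frac m{\kappa_0^2}=\frac{4N}\Lambda,\qquad\frac m{\kappa_0^3}=\frac{8\rho}{\Lambda^2}\lesssim\frac{D^2}{\Lambda^2}$$
we obtain $\kappa s^2\lesssim\epsilon N$ and $sw\lesssim\epsilon N$. Therefore $n_\kappa\lesssim\epsilon N^2$, and these $\kappa$ contribute $O(\kappa_0N^2/\Lambda)=O(m\rho/\Lambda)$ to (\ref{dyadic}).

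Now suppose that $\kappa\ge16m^{1/3}$. Keep each point of $X$ independently with probability $\pi=64\sqrt{m/\kappa^3}\le1$. Note that $\pi\kappa=16(\pi m)^{1/3}\ge64$. By the inequalities of Markov and Chebyshev, some sample has at most $4\pi m$ points, and retains at least $\pi\kappa/2$ points on at least half of the $n_\kappa$ lines. This sample lies on a surface of degree at most $3(\pi m)^{1/3}<\pi\kappa/2$, which must contain those lines. By Lemma \ref{grid},
$$n_\kappa\lesssim N\sqrt{m/\kappa}.$$
These $\kappa$ contribute $O(N\sqrt{mp})=O(\sqrt mN^{3/2})=O(m\rho/\sqrt\Lambda)$ to (\ref{dyadic}).

Altogether $m\rho\lesssim m\rho/\sqrt\Lambda$, as required.
\end{proof}

\subsection{Conclusion of the proof}

Let $A$ be $N$-regular with $N\ge p$, and put $\mu_A=|A|^2/(p^2+1)$. We claim that
\begin{equation}\label{regvar}
\sum_{g\in G}(r_A(g)-\mu_A)^2\lesssim N^3\log p .
\end{equation}
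By Lemma \ref{grid}, Theorem \ref{bulk} applies with $M=4N$, and the right side of (\ref{gap}) is $O(pN^2)$. So the motions with $r_A(g)<C_0N^2/p^2$ contribute $O(pN^2\cdot N/p)=O(N^3)$. The other values of $r_A$ fall into $O(\log p)$ dyadic ranges, and each range contributes $O(N^3)$ by Lemma \ref{rich}. This proves (\ref{regvar}).

Let $A$ and $B$ be regular with parameters $N_A,N_B\ge p$, and let $\nu_{AB}(t)$ count the pairs in $A\times B$ at distance $t$. If two such pairs $(a,b)$ and $(a',b')$ have the same distance $t\in\mathcal T$, then some motion takes $a$ to $a'^*$ and $b$ to $b'^*$. Hence
$$\sum_{t\in\mathcal T}\nu_{AB}(t)^2\le\sum_{g\in G}r_A(g)r_B(g).$$
By (G1), $\sum_gr_A(g)=|A|^2(p\pm1)$, and likewise for $B$. So the right side equals
$$\sum_{g\in G}(r_A(g)-\mu_A)(r_B(g)-\mu_B)+\frac{|A|^2|B|^2}p+O\left(\frac{|A|^2|B|^2}{p^2}\right).$$
Each point of $\Sigma$ is at a distance outside $\mathcal T$ from $O(p)$ others, so
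$$\sum_{t\in\mathcal T}\nu_{AB}(t)=|A||B|-O(p\min\{|A|,|B|\}).$$
Expand the square and use (\ref{regvar}), the Cauchy--Schwarz inequality and $|A|,|B|\lesssim p^2$. We find that
\begin{equation}\label{bilinear}
\sum_{t\in\mathcal T}\left(\nu_{AB}(t)-\frac{|A||B|}p\right)^2\lesssim(N_AN_B)^{\frac32}\log p .
\end{equation}

Finally, partition $E$ as in Lemma \ref{decomp}, and put $N_A=16|E_i|+p$ for each piece $A\subset E_i$. By H\"older's inequality and the hypothesis $|E|\ge p\log p$,
$$\sum_AN_A^{\frac34}\lesssim(\log p)^{\frac54}|E|^{\frac34}+(\log p)^2p^{\frac34}\lesssim(\log p)^{\frac54}|E|^{\frac34}.$$
Since $\nu=\sum_{A,B}\nu_{AB}$, the triangle inequality and (\ref{bilinear}) bound the norm of $\nu-|E|^2/p$ in $\ell^2(\mathcal T)$ by $O(|E|^{3/2}(\log p)^3)$. This is (\ref{var}).

\section{Proof of the arithmetic result: Theorem \ref{arith}}

For $x\in\F_q$ write $\bar x=x^{r^2}$, and let
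$$H=\{x\in\F_q^*:x\bar x\in\F_r\}.$$
This is a subgroup of order $(r-1)(r^2+1)$ containing $\F_r^*$. Its image in $\PP^3(\F_r)$ is a classical ovoid (see \cite{Eb}), and we use the fact that an ovoid has no three collinear points, in the following form.

Suppose that $x$ and $1-x$ both lie in $H$. Then
$$x+\bar x=1+x\bar x-(1-x)(1-\bar x)\in\F_r .$$
So $x$ is a root of a quadratic over $\F_r$. Hence $x\in\F_{r^2}$, which means that $\bar x=x$. It follows that $2x\in\F_r$, and so $x\in\F_r^*$.

The group $H/\F_r^*$ is cyclic of even order $r^2+1$, so all but two of its elements differ from their inverses. Choose one element from each of the resulting $\frac12(r^2-1)$ inverse pairs, and let $A$ be the union of the chosen cosets. Then $A$ has the stated size and $A\cdot A\subset H\setminus\F_r^*$. By the previous paragraph, no two elements of $A\cdot A$ have sum $1$.

\section{Distances: proofs of Theorems \ref{even} and \ref{sphere}}

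\subsection{The plane and the two-dimensional sphere}

Let $E\subset\Sigma$ be non-empty. Each missing distance in $\mathcal T$ contributes $|E|^4/p^2$ to the left side of (\ref{var}). Hence
\begin{equation}\label{base}
|\F_p\setminus\Delta(E)|\lesssim\frac{p^2(\log p)^6}{|E|}.
\end{equation}
The possible missing value $4c$ is absorbed because $|E|\lesssim p^2$, and the bound is trivial when $|E|<p\log p$.

\subsection{Descent in the dimension}

Part (i) of the next lemma is a form of the extraction theorem of Pham, Shen and Xue \cite{PSX}. Part (ii) adapts it to spheres.

\begin{lemma}\label{descent}
Let $Q$ be a non-degenerate form on $\F_p^d$ and let $E\subset\F_p^d$ be non-empty. In each of the following cases there are a non-degenerate form $Q'$ on $\F_p^{d-2}$ and a set $E'\subset\F_p^{d-2}$ all of whose $Q'$-distances are $Q$-distances of $E$.
\begin{enumerate}
\item[(i)] If $d\ge4$, we may take $|E'|\gtrsim\min\{|E|/p,\,p^{d-2}\}$.
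\item[(ii)] If $d\ge5$ and $E\subset\{Q=c\}$ with $c\ne0$, we may take $E'\subset\{Q'=c\}$ with $|E'|\gtrsim\min\{|E|/p,\,p^{d-3}\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be an isotropic direction; the number of these is comparable to $p^{d-2}$. The form $Q$ induces a non-degenerate form on $v^\perp/v$. Projection along $v$ preserves distances within any translate of $v^\perp$, and it maps $v^\perp\cap\{Q=c\}$ into $\{Q'=c\}$. So we need a hyperplane of this kind in which many lines of direction $v$ meet $E$.

Call a line \emph{admissible} if its direction $v$ is isotropic and, in case (ii), it lies in $v^\perp$. Let $I$ be the number of incidences between $E$ and the admissible lines, and let $\nu(0)$ count the pairs in $E\times E$ at distance zero. By the Cauchy--Schwarz inequality, at least
\begin{equation}\label{lines}
\frac{I^2}{I+\nu(0)}
\end{equation}
admissible lines meet $E$. To bound $\nu(0)$ we use the standard estimate (\cite{HIKR,Vi}) that $m$ points and $m$ hyperplanes in $\F_p^j$ have $O(m^2/p+p^{\frac{j-1}2}m)$ incidences.

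In case (i), $I$ is comparable to $p^{d-2}|E|$. Lifting $x$ to $(x,Q(x))\in\F_p^{d+1}$ gives
$$\nu(0)\lesssim|E|^2/p+p^{\frac d2}|E|,\qquad\text{where }\tfrac d2\le d-2 .$$
So (\ref{lines}) is $\gtrsim\min\{p^{d-2}|E|,p^{2d-3}\}$. These lines are shared among the $O(p^{d-1})$ translates of the hyperplanes $v^\perp$, and (i) follows.

In case (ii), each $x^\perp$ with $x\in E$ is non-degenerate of dimension at least four, so $I$ is comparable to $p^{d-3}|E|$. Two points of the sphere are at distance zero exactly when their inner product is $c$. Hence
$$\nu(0)\lesssim|E|^2/p+p^{\frac{d-1}2}|E|,\qquad\text{where }\tfrac{d-1}2\le d-3 .$$
So (\ref{lines}) is $\gtrsim\min\{p^{d-3}|E|,p^{2d-5}\}$. These lines are shared among the $O(p^{d-2})$ hyperplanes $v^\perp$, and (ii) follows.
\end{proof}

To prove Theorem \ref{even}, apply part (i) $\frac d2-1$ times. This gives a planar set of size $\gtrsim\min\{|E|p^{1-\frac d2},p^2\}$, to which we apply (\ref{base}).

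To prove Theorem \ref{sphere}, apply part (ii) $\frac{d-3}2$ times. This gives a subset of a two-dimensional sphere of size $\gtrsim\min\{|E|p^{\frac{3-d}2},p^2\}$, and (\ref{base}) again completes the proof.

\subsection{Optimality of the exponents}\label{optimal}

The examples follow those of \cite{HIKR}. Let $1\le j\le p-1$.

For even $d$, take a totally isotropic subspace $W$ of dimension $\frac d2-1$ and a non-isotropic vector $e\in W^\perp$. The set $W+\{e,2e,\dots,je\}$ has $jp^{\frac d2-1}$ points and at most $j$ distances.

For odd $d$, take a totally isotropic $W$ of dimension $\frac{d-3}2$ and a non-degenerate plane in $W^\perp$. The unit circle of this plane is an orbit of a cyclic group of rotations, of order at least $p-1$. Let $B$ consist of $j$ consecutive points of the orbit. Then $W+B\subset S$ has $jp^{\frac{d-3}2}$ points and at most $j$ distances.

Taking $j=o(p)$ shows that neither exponent can be lowered.

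\end{document}
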